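\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{subsection}{section}
\numberwithin{equation}{subsection}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fC{\mathfrak{C}}
\newcommand\fN{\mathfrak{N}}
\newcommand\KK{\mathbb{K}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\lmin{\lambda_{\min}}
\newcommand\lmax{\lambda_{\max}}
\newcommand\sm{\mathrm{sm}}
\newcommand\rk{\operatorname{rk}}
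\newcommand\Hom{\operatorname{Hom}}
\newcommand\Spf{\operatorname{Spf}}

\begin{document}

\title[Fano varieties over perfect function fields]
{Rational points of Fano varieties over perfect function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. We prove
that a family of Fano varieties over a $k$-curve acquires a section after
base change by a power of Frobenius. Equivalently, Fano varieties have
rational points over all perfect fields of transcendence degree one over $k$.

These fields are $C_1$, and the question whether a Fano variety over a $C_1$
field has a point goes back to Manin and Lang, see \cite{Es03,Es23}. The
answer is yes over finite fields \cite{Es03} and over function fields of
complex curves \cite{GHS}. Over the function field of a $k$-curve, de Jong
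and Starr \cite{dJS} find a point on any normal, separably rationally
connected projective variety. Shen \cite{Shen} finds a purely inseparable
point when two general points are joined by a free rational curve. Neither
theorem covers all Fano varieties: Waldron and Witaszek \cite{WW} have
constructed a smooth Fano fourfold in characteristic $2$ with no free
rational curve. Rational connectedness alone does not suffice either, see
\ref{Sec:nonex}.

We work with slopes of tangent sheaves instead of rational curves. The
foliation techniques come from \cite{Miyaoka,Ekedahl}, and Shen already
iterates quotients by foliations. We combine them with Langer's
Harder--Narasimhan theory \cite{La04}, a count of sections in the manner of
\cite{Bost,BM}, and the Frobenius trace, used as in semipositivity theorems
\cite{Patakfalvi}. Arguments of the same shape in characteristic $0$ are in
\cite{Zhang,CP}. The closest recent result we know in characteristic $p$ is
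the theorem of Jovinelly, Lehmann and Riedl \cite{JLR} that globally
$F$-regular varieties are rationally chain connected.

\subsection{$F$-Fano varieties}

Varieties are geometrically integral, $F$ is the absolute Frobenius, and
$q=p^e$. The Fano condition is used only through the following property.

\begin{definition}\label{Def:F-Fano}
A normal projective variety $X$ over a perfect field of characteristic $p$
is {\em $F$-Fano} if for every effective Cartier divisor $D$ there exist
$e>0$, a globally generated line bundle $A$, and an $\cO_X$-linear map
$$\tau:F^e_*(A(D))\to\cO_X$$
whose restriction to $F^e_*A$ is surjective.
\end{definition}

\begin{lemma}\label{Lem:F-Fano}
A normal projective variety $X$ over a perfect field of characteristic $p$
is $F$-Fano in each of the following cases:
\begin{enumerate}
\item $X$ is smooth and $-K_X$ is nef and big;
\item there is a strongly $F$-regular pair $(X,\Delta)$ with $-(K_X+\Delta)$
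ample, of Cartier index prime to $p$;
\item $X$ is globally $F$-regular.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), Kodaira's lemma gives an effective $\QQ$-divisor $\Delta$, with
denominators prime to $p$ and multiplicity $<1/2$ at all points, such that
$-(K_X+\Delta)$ is ample. In cases (1) and (2) take $e$ large and divisible,
let $A=\cO_X((1-q)(K_X+\Delta)-D)$, and let $\tau$ be the trace. Then $A$ is
globally generated. Surjectivity holds in case (1) because a local equation
of $(q-1)\Delta+D$ has multiplicity $<q$, and so lies outside
$\mathfrak m^{[q]}$. In case (2) it holds by strong $F$-regularity, see
\cite[\S3]{SS}. In case (3) take $A=\cO_X$ and let $\tau$ split
$\cO_X\to F^e_*\cO_X(D)$.
\end{proof}

\subsection{Rational points}

The main theorem is the following.

\begin{theorem}\label{maintheorem}
Let $\kappa$ be a perfect field of transcendence degree one over $k$. Every
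$F$-Fano variety over $\kappa$ has a $\kappa$-point. In particular this
holds for every smooth Fano variety over $\kappa$.
\end{theorem}

There is no restriction on $p$ or on the dimension. Taking for $\kappa$ the
perfect closure of a function field gives:

\begin{corollary}
Let $B$ be a smooth curve over $k$, and let $\cX\to B$ be a proper morphism
whose generic fiber is a smooth Fano variety. For some $e$, the pullback of
$\cX$ along $F^e:B\to B$ has a section. In particular the index of the
generic fiber is a power of $p$.
\end{corollary}

We do not know whether one can take $e=0$ here. Thus the question of Manin
and Lang is answered for the perfect closure of $k(B)$, but not for $k(B)$
itself.

The proof has two independent parts.

\begin{theorem}\label{Th:cover}
Let $X$ be an $F$-Fano variety of positive dimension over a perfect field
$\kappa$. There is a finite purely inseparable $\kappa$-morphism $Y\to X$,
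with $Y$ a normal variety, such that $T_Y$ is ample on a general complete
intersection curve of suitable multidegree in $Y$.
\end{theorem}

\begin{theorem}\label{Th:section}
Let $K$ be the function field of a curve over $k$, and let $Y$ be a
projective $K$-variety. Suppose that the smooth locus of $Y$ contains a
smooth projective geometrically connected $K$-curve on which $T_Y$ is ample.
Then $Y(K^{1/q})\neq\emptyset$ for some $q$.
\end{theorem}

Curves of arbitrary genus with ample restricted tangent bundle were studied
by Gounelas \cite{Gounelas}.

To deduce Theorem \ref{maintheorem}, take $Y\to X$ from Theorem
\ref{Th:cover}. Since $\kappa$ is infinite, a general complete intersection
curve can be chosen over $\kappa$. It is smooth, geometrically connected,
and contained in the smooth locus of $Y$. Both $Y$ and the curve are defined
over some function field $K\subset\kappa$. Theorem \ref{Th:section} gives a
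point of $Y$ over $K^{1/q}\subset\kappa$, and we take its image in $X$.

\subsection{Organization}
Section \ref{Sec:slopes} sets up slopes on purely inseparable models.
Section \ref{Sec:positivity} proves Proposition \ref{Prop:positive}, which
is the main step. Together with the restriction result of Appendix
\ref{Sec:restriction}, it gives Theorem \ref{Th:cover}. Theorem
\ref{Th:section} is proved in Section \ref{Sec:sections}. Section
\ref{Sec:examples} contains examples and an application to fixed points.

\section{Slopes and foliations}\label{Sec:slopes}

In this section and the next, $X$ is a normal projective variety of
dimension $n\geq1$ over a perfect field $\kappa$ of characteristic $p$, and
$H$ is an ample divisor on $X$. We write $x^+=\max(x,0)$.

\subsection{Models}
Let $\KK$ be the perfect closure of $\kappa(X)$. A field lying between
$\kappa(X)^q$ and $\kappa(X)^{1/q}$, for some $q$, is the function field of
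a normal projective $\kappa$-variety $Y$ with the same underlying space as
$X$, where $\cO_Y=\kappa(Y)\cap\cO_X^{1/q}$. We call $Y$ a {\em model}. We
write $Y\leq Y'$ if $\kappa(Y)\subset\kappa(Y')$. In that case there is a
finite purely inseparable $\kappa$-morphism $Y'\to Y$. The models with
function fields $\kappa(Y)^q$ and $\kappa(Y)^{1/q}$ are denoted $Y^q$ and
$Y^{1/q}$.

Sheaves on models are coherent and torsion free, and {\em we discard closed
subsets of codimension at least two} whenever convenient. Models then become
smooth, the morphisms between them flat, and sheaves locally free. On $X$ we
put $\deg E=c_1(E)\cdot H^{n-1}$. This degree extends uniquely to all models
so as to be invariant under pullback. The isomorphism $\cO_Y\to\cO_{Y^q}$,
$f\mapsto f^q$, carries sheaves on $Y$ to sheaves on $Y^q$, and $T_Y$ to
$T_{Y^q}$. We call this {\em transport}. It multiplies degrees by $q$.

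\subsection{Strong slopes}\label{Sec:strong}
We use two theorems from \cite[Theorems 2.7 and 6.1]{La04}. For a sheaf $E$
on $Y$ and $q\gg0$, the Harder--Narasimhan filtration of the pullback of $E$
to $Y^{1/q}$ has strongly semistable graded pieces. A tensor product of
strongly semistable sheaves is strongly semistable. Both are proved there
for smooth varieties with nef polarizations. They extend to normal varieties
by pulling back to a generically \'etale alteration; see also \cite{La23}.

We call this filtration the {\em strong filtration} of $E$, and we list its
slopes with multiplicity as
$$\lmax(E)=\lambda_1(E)\geq\dots\geq\lambda_{\rk E}(E)=\lmin(E).$$
These numbers are invariant under pullback between models, so we often omit
pullbacks from the notation. For real $t$ put
$$\Phi_t(E)=\sum_i(\lambda_i(E)+t)^+.$$
This is the maximum of $\deg E'+t\rk E'$ over subsheaves $E'$ of pullbacks
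of $E$. The following rules are immediate, and we use them without comment.
\begin{enumerate}
\item The slopes of $E^\vee$ are the $-\lambda_i(E)$. Those of $E\otimes E'$
are the $\lambda_i(E)+\lambda_j(E')$.
\item A nonzero quotient of $E$ has $\lmin\geq\lmin(E)$. A lower bound for
$\lmin$ passes to extensions. If $\lmin(E)>\lmax(E')$ then $\Hom(E,E')=0$.
\item A subsheaf $E'\subset E$ of rank $i$ has $\lmin(E')\leq\lambda_i(E)$
and $\deg E'\leq\lambda_1(E)+\dots+\lambda_i(E)$.
\item For an exact sequence $0\to E'\to E\to E''\to0$ we have
$\Phi_t(E')\leq\Phi_t(E)\leq\Phi_t(E')+\Phi_t(E'')$.
\end{enumerate}
For a model $Y$ we set
$$\lambda_i(Y)=\lambda_i(T_Y),\qquad\lambda_0(Y)=+\infty,\qquad
\nu(Y)=(-\lambda_n(Y))^+.$$

\subsection{Foliations}
A {\em foliation} on $Y$ is a saturated subsheaf $\cF\subset T_Y$ closed
under brackets and $p$-th powers. The functions killed by $\cF$ define a
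model $Y/\cF$ with $Y^p\leq Y/\cF\leq Y$. We put
$$Y[\cF]=(Y/\cF)^{1/p}\geq Y.$$
In formal coordinates where $\cF=\langle\partial_1,\dots,\partial_r\rangle$,
this adjoins the $p$-th roots of $x_{r+1},\dots,x_n$. The differential of
$\pi:Y[\cF]\to Y$ gives an exact sequence
\begin{equation}\label{Eq:Ekedahl}
0\to\cF'\to T_{Y[\cF]}\to\pi^*\cF\to0,\qquad
\lambda_i(\cF')=\tfrac1p\lambda_i(T_Y/\cF),
\end{equation}
where $\cF'$ is a foliation with $Y[\cF]/\cF'=Y$. The formula for the slopes
holds because the transport of $\cF'$ to $Y/\cF$ pulls back to $T_Y/\cF$ on
$Y$; see \cite{Ekedahl}.

\begin{lemma}\label{Lem:push}
Let $\cF$ be a foliation of rank $r$ on $Y$, let $\psi:Y\to Y/\cF$ be the
quotient, and let $E$ be a nonzero sheaf on $Y$.
\begin{enumerate}
\item We have $\lmin(\psi_*E)\geq\lmin(E)-np\,\lmax(\cF)^+$.
\item If $\lmin(\cF)\geq\lambda$, then
$\Phi_t(\psi_*E)\leq\sum_a\Phi_{t-\lambda|a|}(E)$. Here $a$ runs over
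$\{0,\dots,p-1\}^r$ and $|a|=a_1+\dots+a_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
As in \cite{Sun}, filter $\psi^*\psi_*E$ by the powers of the ideal of the
diagonal in $Y\times_{Y/\cF}Y$. The graded pieces are $E\otimes P_l$, for
$0\leq l\leq r(p-1)$, where $P_l$ is the truncated symmetric power of
$\cF^\vee$. It has a local basis consisting of the monomials $x^a$ with
$|a|=l$ and all $a_i<p$. It is a quotient of $(\cF^\vee)^{\otimes l}$, and
symmetrization embeds it in $(\cF^\vee)^{\otimes l}$. Its slopes therefore
lie between $-l\lmax(\cF)$ and $-l\lmin(\cF)$. Both claims follow.
\end{proof}

\begin{lemma}\label{Lem:gap}
Suppose that $0<i<n$ and $g=\lambda_i(Y)-\lambda_{i+1}(Y)>0$. Let $E_i$ be
the step of rank $i$ in the strong filtration of $T_Y$.
\begin{enumerate}
\item If $E_i$ is not defined on $Y$, there is a foliation $\cF\neq T_Y$
with $\lmax(T_Y/\cF)\leq-g$. In particular $E_i$ is defined on $Y$ if
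$g>\nu(Y)$.
\item If $E_i$ is defined on $Y$, and both $2\lambda_i(Y)$ and
$p\lambda_i(Y)$ exceed $\lambda_{i+1}(Y)$, then $E_i$ is a foliation.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $q>1$ be minimal such that $E_i$ is defined on $Y'=Y^{1/q}$, and let
$E$ be the pullback of $T_Y$ to $Y'$. Since $E$ comes from $(Y')^p$, it has
a canonical connection $\nabla$ with zero curvature and zero $p$-curvature.
Let $\cF$ be the kernel of the second fundamental form
$$T_{Y'}\to E_i^\vee\otimes(E/E_i).$$
It consists of the vector fields $\theta$ with $\nabla_\theta E_i\subset
E_i$. Since $\nabla_{[\theta,\theta']}=[\nabla_\theta,\nabla_{\theta'}]$ and
$\nabla_{\theta^p}=\nabla_\theta^p$, it is a foliation. By Cartier descent
and the minimality of $q$, it is not all of $T_{Y'}$. The slopes of
$T_{Y'}/\cF$ are at most $-g$. Transport to $Y$ multiplies them by $q$.

(2) The bracket and the $p$-th power induce linear maps from
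$E_i\otimes E_i$ and $F^*E_i$ to $T_Y/E_i$. Comparing slopes shows that both
vanish.
\end{proof}

\begin{lemma}\label{Lem:negative}
For every model $S_0$ and every $\epsilon>0$ there is a finite chain
$S_{i+1}=S_i[\cF_i]$, with $\lmax(T_{S_i}/\cF_i)<0$ for all $i$, whose last
term $S$ has $\nu(S)<\epsilon$. Direct image along $S\to S_0$ does not
decrease $\lmin$.
\end{lemma}

\begin{proof}
Put $\gamma=(2p)^{-n}$. We first show that a model $Y$ with $\nu=\nu(Y)>0$
has a foliation $\cF\neq T_Y$ with $\lmax(T_Y/\cF)\leq-\gamma\nu$. Consider
the $n$ disjoint intervals $(-u,-u/2p]$, where $u=\nu/(2p)^s$ and
$0\leq s<n$. None contains $\lambda_n(Y)=-\nu$, so one of them contains no
slope of $T_Y$. For this $u$ there is an $i$ with $0\leq i<n$,
$\lambda_i(Y)>-u/2p$ and $\lambda_{i+1}(Y)\leq-u$. If $i=0$, take $\cF=0$.
If $i>0$ and $E_i$ is defined on $Y$, take $\cF=E_i$, using Lemma
\ref{Lem:gap}(2). Otherwise use Lemma \ref{Lem:gap}(1). In all cases
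$\lmax(T_Y/\cF)\leq-u/2\leq-\gamma\nu$.

For this foliation, \eqref{Eq:Ekedahl} gives
$$\deg T_{Y[\cF]}\geq\deg T_Y+\gamma\nu/2,\qquad
\Phi_0(T_{Y[\cF]})\leq\Phi_0(\cF)\leq\Phi_0(T_Y).$$
Repeat the construction starting from $S_0$. The degrees $\deg T_{S_i}$ are
bounded above by $\Phi_0(T_{S_0})$, so we reach $\nu<\epsilon$ after finitely
many steps. The last assertion follows from \eqref{Eq:Ekedahl} and Lemma
\ref{Lem:push}(1).
\end{proof}

\section{Positivity}\label{Sec:positivity}

\begin{proposition}\label{Prop:positive}
If $X$ is $F$-Fano, there is a model $Y\geq X$ with $\lmin(T_Y)>0$.
\end{proposition}

The proof occupies this section. Assuming that there is no such model, we
build an infinite tower of foliations. The tower has a nonconstant first
integral, and direct images along it lose almost no slope. These two facts
contradict Definition \ref{Def:F-Fano}.

\medskip

{\sc The number of large slopes.}
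Let $r\in\{0,\dots,n\}$ be the largest integer such that for every $M>0$
some model $Y$ satisfies $\lambda_r(Y)>M\nu(Y)$. If $r=n$, some model has
$\lambda_n(Y)>0$, and $Y^{1/q}$ has the required properties for $q\gg0$.
So we assume $r<n$ and seek a contradiction.

Since $r$ is maximal, there is a constant $C\geq1$ such that
\refstepcounter{subsection}
\begin{equation}\label{Eq:C}
\lambda_{r+1}(Y)\leq C\nu(Y)\quad\text{for every model }Y.
\end{equation}
Put $c=n(C+1)$. For $\lambda>0$, call a model $Y$ {\em $\lambda$-separated}
if
$$\lambda_r(Y)\geq2\lambda\quad\text{and}\quad c\,\nu(Y)<\lambda.$$
By the definition of $r$, such a pair $(Y,\lambda)$ exists.

\medskip

{\sc The tower.}

\begin{lemma}\label{Lem:tower}
Let $Y$ be $\lambda$-separated and put $\nu=\nu(Y)$. There are models
$Y=Y_0\leq Y_1\leq\cdots$ with the following properties.
\begin{enumerate}
\item We have $\nu(Y_j)\leq\nu/p^j$ and $\lambda_r(Y_j)\geq\lambda$.
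\item The strong filtration of $T_{Y_j}$ has a step $\cG_j$ of rank $r$. It
is a foliation on $Y_j$, and $Y_{j+1}=Y_j[\cG_j]$.
\item The differential of $Y_{j+1}\to Y_j$ maps $\cG_{j+1}$ injectively to
$\cG_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $r=0$, take $\cG_j=0$ and $Y_j=Y^{1/p^j}$. Let $r>0$, and suppose that
$Y_j$ satisfies (1). By \eqref{Eq:C},
$$\lambda_r(Y_j)-\lambda_{r+1}(Y_j)>c\nu-C\nu\geq\nu(Y_j).$$
Since also $\lambda_r(Y_j)>0$, Lemma \ref{Lem:gap} shows that $\cG_j$ is a
foliation on $Y_j$. This defines $Y_{j+1}$.

Put $\epsilon=\nu/p^{j+1}$. In the sequence
$0\to\cF'\to T_{Y_{j+1}}\to\cG_j\to0$ of \eqref{Eq:Ekedahl}, the slopes of
$\cF'$ lie in $[-\epsilon,C\epsilon]$. Hence $\nu(Y_{j+1})\leq\epsilon$, and
then $\lambda_{r+1}(Y_{j+1})\leq C\epsilon$ by \eqref{Eq:C}. Taking degrees
gives
\begin{equation}\label{Eq:top}
\sum_{i\leq r}\lambda_i(Y_{j+1})\geq\deg\cG_j-c\epsilon.
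\end{equation}
For $t=-\lambda_r(Y_j)$ we have $\Phi_t(\cF')=0$, and so
$\Phi_t(T_{Y_{j+1}})\leq\Phi_t(\cG_j)=\deg\cG_j+rt$. It follows that
$$\sum_{i<r}\lambda_i(Y_{j+1})\leq\deg\cG_j-\lambda_r(Y_j).$$
Subtracting this from \eqref{Eq:top} gives
$\lambda_r(Y_{j+1})\geq\lambda_r(Y_j)-c\nu/p^{j+1}$. The losses at all steps
add up to at most $c\nu<\lambda$, so (1) holds for $Y_{j+1}$.

For (3), suppose that the kernel $\cG_{j+1}\cap\cF'$ has rank $s\geq1$. Its
degree is at most $sC\epsilon$, and the image of $\cG_{j+1}$ has degree at
most $\deg\cG_j-s\lambda$. By \eqref{Eq:top} we get
$s(\lambda-C\epsilon)\leq c\epsilon$. Thus
$\lambda\leq(c+C)\epsilon\leq c\nu$, contrary to the hypothesis.
\end{proof}

Fix a $\lambda$-separated model $Y$. Replacing $(Y,\lambda)$ by
$(Y^q,q\lambda)$, we may assume that $Y\leq X$. We keep the notation $\nu$,
$Y_j$, $\cG_j$ of the lemma, and put $Z_j=Y_j^{p^j}$. Then
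$$X\geq Y=Z_0\geq Z_1\geq Z_2\geq\cdots,$$
and $Z_{j+1}$ is the quotient of $Z_j$ by the transport of $\cG_j$. That
foliation has rank $r$ and all slopes at least $p^j\lambda$.

\medskip

{\sc A first integral.}

\begin{lemma}\label{Lem:integral}
The field $\bigcap_j\kappa(Z_j)$ contains a function $z\notin\kappa$.
\end{lemma}

\begin{proof}
Let $L$ be a very ample line bundle on $Y$, and put $W=H^0(Y,L)$ and
$t=\deg L$. Let $I_j$ be the subsheaf generated by $W$ in the direct image
of $L$ on $Z_j$. It has nonnegative degree. Applying Lemma
\ref{Lem:push}(2) $j$ times, we obtain
$$t\rk I_j\leq\Phi_t(I_j)\leq
\sum_{a\in\{0,\dots,p^j-1\}^r}(2t-\lambda|a|)^+\leq2t\,(1+2t/\lambda)^r.$$
When $L$ is replaced by $L^m$, the resulting bound for $\rk I_j$ is $O(m^r)$,
uniformly in $j$, while $\dim W$ grows like $m^n$. Since $r<n$, we can choose
$L$ so that $\rk I_j<\dim W$ for all $j$.

A basis of $W$ is then linearly dependent over every $\kappa(Z_j)$. Choose a
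minimal subset with this property. For $j\gg0$ its proper subsets are
independent over $\kappa(Z_j)$, so it satisfies a unique relation over
$\kappa(Z_j)$ with first coefficient $1$. This relation does not depend on
$j$. Its coefficients lie in $\bigcap_j\kappa(Z_j)$, and they do not all lie
in $\kappa$.
\end{proof}

{\sc Direct images along the tower.}
Lemma \ref{Lem:push} bounds the loss of slope along $Y_{j+e}\to Y_j$ by a
multiple of $\nu/p^j$. We need the stronger bound below.

\begin{lemma}\label{Lem:loss}
Let $\pi:Y_{j+e}\to Y_j$ be the projection and let $E$ be a nonzero sheaf on
$Y_{j+e}$. Then
$$\lmin(\pi_*E)\geq\lmin(E)-n\nu/p^{j+e}.$$
\end{lemma}

\begin{proof}
Call a model $S$ {\em intermediate} if $Y_j\leq S\leq Y_l$ for some $l$. For
such $S$, let $G_S\subset T_S\otimes\KK$ be the $\KK$-span of the
restrictions to $\kappa(S)$ of the derivations in $\cG_l$. By Lemma
\ref{Lem:tower}(3), this space has dimension $r$ and does not depend on $l$.
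Since $\cG_l$ injects into the pullback of $T_S$ and has all slopes at least
$\lambda$, we have:
\begin{enumerate}
\item[(a)] $\lambda_r(S)\geq\lambda$.
\item[(b)] If $\cF$ is a foliation on $S$ with $\lmax(T_S/\cF)<\lambda$,
then $G_S\subset\cF\otimes\KK$. Functions killed by $\cF$ are then killed by
$\cG_l$, so $S[\cF]\leq Y_{l+1}$ is again intermediate.
\end{enumerate}

Apply Lemma \ref{Lem:negative} to $Y_j$. We get a model $S$, intermediate by
(b), for which $\nu'=\nu(S)$ is as small as we wish. By (a), $S$ is
$(\lambda/2)$-separated once $c\nu'<\lambda/2$. Let $S=S_0\leq S_1\leq\cdots$
be its tower from Lemma \ref{Lem:tower}, with foliations $\cG'_i$. We have
$\lmax(T_{S_i}/\cG'_i)\leq C\nu'/p^i<\lambda$. So by (b) and induction, each
$S_i$ is intermediate and $\cG'_i\otimes\KK=G_{S_i}$.

We claim that $Y_{j+i}\leq S_i$ for all $i$. This holds for $i=0$. If it
holds for $i$, a function on $Y_{j+i}$ killed by $\cG_{j+i}$ is killed by
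$G_{S_i}$, and hence by $\cG'_i$. So it holds for $i+1$.

We thus have a morphism $\rho:S_e\to Y_{j+e}$. Its differential embeds
$\cG'_e$ in $\cG_{j+e}$, so $\deg\cG'_e\leq\deg\cG_{j+e}$. The relative
dualizing sheaf of $\rho$ therefore satisfies
$$\deg\omega_\rho=\deg T_{Y_{j+e}}-\deg T_{S_e}\geq-n\nu/p^{j+e}-nC\nu'.$$
Put $E'=\rho^*E\otimes\omega_\rho$. The trace $\rho_*\omega_\rho\to\cO$ of
a finite flat surjective morphism is surjective. So $\pi_*E$ is a quotient of
$\pi_*\rho_*E'$. We compute the latter along the other route
$$S_e\to\dots\to S_0\to Y_j.$$
By \eqref{Eq:Ekedahl} and Lemma \ref{Lem:push}(1), the step
$S_{i+1}\to S_i$ lowers $\lmin$ by at most $nC\nu'/p^i$. By Lemma
\ref{Lem:negative}, the last step does not lower it. Hence
$$\lmin(\pi_*E)\geq\lmin(E)-n\nu/p^{j+e}-3nC\nu'.$$
Now let $\nu'$ tend to $0$.
\end{proof}

{\sc The Frobenius trace.}
Let $\psi_j:X\to Z_j$ be the projection. For a line bundle $L$ on $X$ and a
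nonzero subspace $W\subset H^0(X,L)$, define
$$m_j(W)=\sup_I\lmin(I),$$
where $I$ runs over the subsheaves of $\psi_{j*}L$ whose generic fiber
contains $W$. Then
\refstepcounter{subsection}
\begin{equation}\label{Eq:mj}
0\leq m_j(W)\leq\deg L,\qquad m_j(W_1W_2)\geq m_j(W_1)+m_j(W_2).
\end{equation}
The lower bound comes from the subsheaf generated by $W$. The upper bound
comes from the nonzero map $\psi_j^*I\to L$. The last inequality comes from
the image of $I_1\otimes I_2$ under multiplication.

Let $z$ be as in Lemma \ref{Lem:integral}. As $X$ is geometrically integral,
$z$ is transcendental over $\kappa$, so its polar divisor on $X$ has degree
$h>0$. Choose an effective Cartier divisor $D$ on $X$ containing this polar
divisor, and let $s$ be the canonical section of $\cO_X(D)$. The polar
divisor of $z$ on $Z_j$ defines a subsheaf of $\psi_{j*}\cO_X(D)$ of rank
one and degree $h$ which contains $s$. Hence
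$$m_j(\kappa s)\geq h\quad\text{for all }j.$$

Choose an integer $N$ with $Nh>n\nu$. Apply Definition \ref{Def:F-Fano} to
$ND$, obtaining $e$, $A$ and $\tau$. For a sufficiently high power $L$ of an
ample line bundle, with $W=H^0(X,L)$, the maps
$$\operatorname{Sym}^qW\otimes H^0(A)\to H^0(L^q)\otimes H^0(A)\to
H^0(L^q\otimes A)\xrightarrow{\ \tau\ }H^0(L)$$
are all surjective. For the last two this is Serre vanishing, since $A$ is
globally generated and $\tau$ is surjective on $F^e_*A$. So the space
$$W'=W^q\cdot H^0(A)\cdot s^N\subset H^0(X,L^q\otimes A(ND)),$$
where $W^q$ is spanned by the products of $q$ elements of $W$, satisfies
$\tau(W')=W$. By \eqref{Eq:mj},
$$m_{j+e}(W')\geq q\,m_{j+e}(W)+Nh.$$

Let $I\subset\psi_{j+e*}(L^q\otimes A(ND))$ be a subsheaf whose generic fiber
contains $W'$. Let $I'$ be $I$ regarded as an $\cO_{Z_j}$-module through
$f\mapsto f^q$. It is obtained by transporting $I$ to
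$Z_{j+e}^{1/q}=Y_{j+e}^{p^j}$, which divides slopes by $q$, and then taking
the direct image to $Y_j^{p^j}=Z_j$. Lemma \ref{Lem:loss}, transported by
$p^j$, gives
$$\lmin(I')\geq\frac{\lmin(I)}q-\frac{n\nu}q.$$
Since $\tau(f^qu)=f\tau(u)$, the map $\tau:I'\to\psi_{j*}L$ is
$\cO_{Z_j}$-linear. The generic fiber of its image contains $\tau(W')=W$, so
$m_j(W)\geq\lmin(I')$. Taking the supremum over $I$, we find
$$m_j(W)\geq m_{j+e}(W)+\frac{Nh-n\nu}q\quad\text{for all }j.$$
The last term is positive and independent of $j$. This is impossible, since
all the $m_j(W)$ lie in $[0,\deg L]$. Proposition \ref{Prop:positive} is
proved. \qed

\medskip

Theorem \ref{Th:cover} now follows from Proposition \ref{Prop:restriction}.

\section{Sections}\label{Sec:sections}

We prove Theorem \ref{Th:section}. As in \cite{GHS,dJS}, we deform a
multisection, keeping it fixed near the bad fibers, until a section splits
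off. The curve attached to the multisection need not be rational, and the
obstructions are removed by Frobenius pullback.

Let $B$ be the smooth projective curve with $k(B)=K$, and let $\cY\to B$ be
a flat projective model of $Y$. Resolving the closure of the given curve, we
get a smooth projective surface $\Sigma$ with a morphism
$\sigma:\Sigma\to\cY$. Choose a finite set $S\subset B$ such that over
$B\smallsetminus S$:
\begin{enumerate}
\item $\Sigma\to B$ is smooth with connected fibers, and $\cY\to B$ has
integral fibers;
\item $\sigma$ lands in the smooth locus $\cY^\sm$ of $\cY\to B$, and
$\sigma^*T_{\cY/B}$ is ample on the fibers of $\Sigma$.
\end{enumerate}
Fix a closed point $b\notin S$. Let $D=\Sigma_b$, and let $g$ be its genus.

For a morphism $V\to U$ we write $V^{[e]}=V\times_{U,F^e}U$. This commutes
with base change in $U$. If $V\to U$ is smooth, a section with normal bundle
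$E$ induces a section of $V^{[e]}$ with normal bundle $F^{e*}E$. We must
show that $\cY^{[e]}\to B$ has a $K$-point for some $e$.

Recall that a bundle $E$ on a smooth projective curve is ample if and only
if $\lmin(E)>0$ \cite{Barton}. Also, $\lmin(E)$ is the infimum of the ratios
$(\cO(1)\cdot\Gamma)/\delta$, over irreducible curves $\Gamma\subset\PP(E)$
of degree $\delta>0$ over the base. If $E$ is ample on a reduced projective
curve and $J$ is coherent, then
\refstepcounter{subsection}
\begin{equation}\label{Eq:vanishing}
H^1(F^{e*}E\otimes J)=0\quad\text{for }e\gg0.
\end{equation}
On a smooth curve this follows by comparing slopes. In general, $J$ receives
a generically surjective map from the direct image of a bundle on the
normalization, which reduces us to that case.

\medskip

{\sc Smoothening the bad fibers.}
The morphism $\cY\times_B\Sigma\to\Sigma$ has a section given by $\sigma$.
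If the image of a curve $\Xi\subset\Sigma$ lies in the non-smooth locus,
blow up this image. The section lifts to the blow-up. By N\'eron's
smoothening process \cite[\S3.3]{BLR}, after finitely many such steps the
section sends the generic point of $\Xi$ to the smooth locus. Only finitely
many curves $\Xi$ occur, and they lie over $S$.

We obtain an open set $\Sigma^\circ\subset\Sigma$ with finite complement, a
smooth morphism $\cN\to\Sigma^\circ$ with a section, and a $B$-morphism
$\cN\to\cY$. Over $B\smallsetminus S$ we have $\cN=\cY^\sm\times_B\Sigma$.
The normal bundle of the section extends to a vector bundle $E$ on $\Sigma$,
and $E|_D$ is ample.

\medskip

{\sc A positive multisection.}

\begin{lemma}\label{Lem:multisection}
There are a smooth connected projective curve $C$ and morphisms
$C\to\Sigma^\circ$ and $C\to D$ such that:
\begin{enumerate}
\item the pullback of $E$ to $C$ from $\Sigma^\circ$ is ample;
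\item $C\to B$ is finite of degree $d>2g+1$, and \'etale over $b$;
\item the points $c_1,\dots,c_d\in C$ over $b$ have distinct images
$y_1,\dots,y_d$ in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C'$ be a smooth very ample curve on $\Sigma$. Choose $m$ so large that
$C'+mD$ is very ample and
$$\alpha=\lmin(E|_{C'})+m\lmin(E|_D)>0.$$
Let $C_\eta$ be the geometric generic member of $|C'+mD|$. A curve
$\Gamma\subset\PP(E)$ of degree $\delta$ over $C_\eta$ specializes to an
effective cycle whose direct image on $\Sigma$ is $\delta(C'+mD)$. Hence
$\cO(1)\cdot\Gamma\geq\delta\alpha$, and $E$ is ample on $C_\eta$. So $E$ is
ample on a general member $C''$. Such a member lies in $\Sigma^\circ$ and is
transverse to $D$.

Now let $C$ be a general member of a sufficiently positive very ample linear
system on $C''\times D$. It is finite over $C''$, which gives (1). It meets
the curves $\{x\}\times D$, for $x\in C''$ over $b$, transversally and in
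pairwise disjoint subsets of $D$. This gives (2) and (3).
\end{proof}

By (2) and (3), the map $\iota:C\to B\times D$ is an embedding over a
neighborhood of $b$. Let $\bar C$ be its image. Enlarge $S$, keeping
$b\notin S$, so that over $B\smallsetminus S$ the map $C\to B$ is \'etale and
$C\to\bar C$ is an isomorphism.

\medskip

{\sc A pencil on $B\times D$.}
Fix $y_0\in D(k)$. On the curve $D\otimes_kK$, the divisor $\bar C$ is a
closed point of degree $d>2g+1$. By Riemann--Roch there is a rational
function $\varphi$ on $B\times D$ whose horizontal polar divisor is $\bar C$
and which has a simple zero along $B\times\{y_0\}$. We may multiply
$\varphi$ by any nonzero regular function on the affine curve
$B\smallsetminus\{b\}$. So, given an integer $N$, we may assume that the
only possible vertical pole is $\{b\}\times D$, and that $\varphi$ vanishes
to order at least $N$ along the fibers over $S$.

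Let $\cC\subset B\times D\times\mathbb A^1$ be the closure of the graph
$v=1/\varphi$, and let $\widehat\cC$ be its formal completion along $v=0$.
This is flat and proper over $k[[v]]$, and its special fiber is supported on
$\bar C\cup(\{b\}\times D)$. Over $B\smallsetminus(S\cup\{b\})$ the special
fiber is $C$, which is \'etale over $B$. Over that open set there is
therefore a unique isomorphism $C\times\Spf k[[v]]\simeq\widehat\cC$ over
$B\times\Spf k[[v]]$ lifting $\iota$.

\begin{lemma}
If $N$ is large enough, this isomorphism extends to a morphism
$C\times\Spf k[[v]]\to\widehat\cC$ over $B\smallsetminus\{b\}$.
\end{lemma}

\begin{proof}
Let $x\in C$ lie over $S$, and let $t$ and $w$ be local coordinates on $B$
and $D$ centered at $\iota(x)$. Write $\varphi=t^NP_1/P_0$, where $P_0$ is a
local equation of $\bar C$ and $P_1$ is regular. Then $\cC$ is given by
$P_0=vt^NP_1$. The function $\delta=\iota^*(\partial P_0/\partial w)$ is
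nonzero, since $\bar C$ is generically \'etale over $B$. Choose $N$ so that
$\delta^2$ divides $t^N$ at each of the finitely many points $x$.

Deform $\iota$ over $B$ by $w\mapsto w+\delta\zeta$, with
$\zeta\in v\cO_C[[v]]$. After division by $\delta^2$, the equation of $\cC$
becomes
$$\zeta+\zeta^2R_0(\zeta)=v\,(t^N/\delta^2)\,R_1(\zeta),$$
where $R_0$ and $R_1$ are power series with coefficients regular near $x$.
This can be solved by successive approximation. By uniqueness over the
\'etale locus, the solution extends the given isomorphism.
\end{proof}

Glue $C\times\Spf k[[v]]$, taken over $B\smallsetminus\{b\}$, to
$\widehat\cC$, taken over $B\smallsetminus S$. The result is a formal scheme
$\fC$, flat over $k[[v]]$, with a finite morphism $\fC\to\widehat\cC$ that
is an isomorphism over $B\smallsetminus S$. Its reduced special fiber
$\Gamma$ is a subcurve of the nodal curve $C\cup D$ in which $c_i$ is
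identified with $y_i$.

Define a smooth formal scheme $\fN\to\fC$ by
$$\fN=\cN\times_\Sigma\fC\ \text{ over }B\smallsetminus\{b\},\qquad
\fN=\cY^\sm\times_B\fC\ \text{ over }B\smallsetminus S.$$
The first product uses the projection $\fC\to C\to\Sigma^\circ$. This is a
$B$-morphism, so the two definitions agree on the overlap. There is a
$B$-morphism $\fN\to\cY$.

\medskip

{\sc Lifting the pencil.}

\begin{lemma}\label{Lem:lift}
For some $e$, the morphism $\fN^{[e]}\to\fC$ has a section.
\end{lemma}

\begin{proof}
Over $C$ the scheme $\fN$ is the pullback of $\cN$, and over $D$ it is
$\cY^\sm_b\times D$. Each has a section with ample normal bundle, namely the
pullback of $E$. These two sections need not agree at the nodes. By
\eqref{Eq:vanishing}, for $e_0\gg0$ we have
$$H^1\big(C,(F^{e_0*}E)(-\textstyle\sum c_i)\big)=
H^1\big(D,(F^{e_0*}E)(-\textstyle\sum y_i)\big)=0.$$
Consider the two schemes of sections of $\fN^{[e_0]}$, over $C$ and over
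$D$. By this vanishing, their evaluation maps at the $d$ nodes are smooth at
the given sections. So on each curve, the sections with ample normal bundle
take all values in a nonempty open subset of $((\cY^\sm_b)^{[e_0]})^d$. This
variety is irreducible, so the two open subsets meet. We get a section of
$\fN^{[e_0]}$ over $\Gamma$ with ample normal bundle $E_\Gamma$.

For $e\geq e_0$ it induces a section of $\fN^{[e]}$ over $\Gamma$, which we
extend step by step. Let $J$ be the ideal of $\Gamma$ in $\fC$, and filter
$\cO_\fC$ by the ideals $v^iJ^l+(v^{i+1})$. The graded pieces are coherent
$\cO_\Gamma$-modules. Since $v$ is not a zero divisor, they fall into
finitely many isomorphism classes $J_1,\dots,J_m$. All obstructions lie in
the groups
$$H^1(\Gamma,F^{(e-e_0)*}E_\Gamma\otimes J_l),\qquad1\leq l\leq m.$$
By \eqref{Eq:vanishing} these vanish for $e\gg0$.
\end{proof}

{\sc Specialization to a section.}
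Lemma \ref{Lem:lift} gives a $B$-morphism $\fC\to\cY^{[e]}$. By
Grothendieck's existence theorem it comes from a $B$-morphism
$\cC'\to\cY^{[e]}$, where $\cC'$ is finite over $\cC\otimes_{k[v]}k[[v]]$.
The locus over which this finite map is not an isomorphism is closed and has
finite special fiber, so its generic fiber is finite too. Thus the curve
$\cC\otimes_{k[v]}k((v))$, minus a finite set, has a $B$-morphism to
$\cY^{[e]}$. By spreading out and specializing to a closed point, we may
replace $k((v))$ by a finite extension $L$ of $k(v)=k(\varphi)$. So the
generic fiber of $\cY^{[e]}$ has a point with values in the $K$-algebra
$$R=k(B\times D)\otimes_{k(\varphi)}L.$$

The local ring of $B\times D$ along $B\times\{y_0\}$ contains $K$, has
residue field $K$, and has $\varphi$ as a uniformizer. Completing it gives a
$K$-embedding $k(B\times D)\subset K((\varphi))$. A place of $L$ above
$\varphi=0$ gives an embedding $L\subset k((u))$ with $\varphi\in uk[[u]]$.
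Together they define a $K$-algebra homomorphism $R\to K((u))$. So the generic
fiber of $\cY^{[e]}$ has a $K((u))$-point. Being proper, it has a $K$-point.
This proves Theorem \ref{Th:section}. \qed

\section{Examples}\label{Sec:examples}

\subsection{What the hypotheses exclude}\label{Sec:nonex}
For odd $p$, consider the smooth hypersurface
$$x_0^{p+1}+tx_1^{p+1}+\dots+t^px_p^{p+1}=0$$
in $\PP^p$ over $k(t)$. It has trivial canonical bundle, and it is
geometrically unirational \cite{SK}. It has no point over the perfect
closure of $k(t)$: the $t$-adic valuations of the nonzero terms would lie in
distinct classes of $\ZZ[1/p]/(p+1)$. So Theorem \ref{maintheorem} fails for
rationally connected varieties, and bigness cannot be dropped from Lemma
\ref{Lem:F-Fano}(1).

Theorem \ref{Th:cover} also needs a condition on singularities. The cone
over a smooth plane cubic has ample anticanonical divisor. But each of its
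models $Y$ has a separable dominant rational map to an elliptic curve. This
gives a nonzero map $T_Y\to\cO_Y$, so $T_Y$ is not ample on a general
complete intersection curve.

\subsection{Twisted forms}
Isotrivial families give a fixed point theorem. In characteristic $0$ it
follows from Kodaira vanishing and the holomorphic Lefschetz formula. That
argument is not available here, since $H^1(X,\cO_X)$ can be nonzero
\cite{WW}.

\begin{corollary}
Every automorphism of a smooth Fano variety $X$ over $k$ has a fixed point.
\end{corollary}

\begin{proof}
Suppose first that the automorphism has finite order $m$. Kummer and
Artin--Schreier--Witt theory give a cyclic cover $C\to B=\PP^1$ of degree
$m$ with a totally ramified point $x$. Twisting $X$ by this cover gives a
smooth Fano variety over $k(B)$. By Theorem \ref{maintheorem} it has a point
over some $k(B)^{1/q}$. Such a point is an equivariant morphism
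$C^{1/q}\to X$, and the image of $x$ is a fixed point.

In general, spread out $X$ and the automorphism over an integral scheme of
finite type over $\mathbb F_p$. At each closed point the automorphism has
finite order, since it is defined over a finite field and preserves an ample
line bundle. The fixed locus is proper over the base and its image contains
all closed points. So it meets the generic fiber.
\end{proof}

\appendix

\section{Restriction to curves}\label{Sec:restriction}

In this appendix we prove the following statement.

\begin{proposition}\label{Prop:restriction}
Let $Y$ be a normal projective variety of dimension $n\geq1$ over a perfect
field of characteristic $p$, and let $H$ be an ample divisor for which
$\lmin(T_Y)>0$. Then $T_Y$ is ample on a general complete intersection curve
of suitable multidegree.
\end{proposition}

Write $\mu_{\min}$ and $\mu_{\max}$ for the extreme slopes of the ordinary
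Harder--Narasimhan filtration. We use the Mehta--Ramanathan theorem
\cite{MR}, in its form for normal varieties \cite{La23}. It says that on a
normal projective variety of dimension at least two, the Harder--Narasimhan
filtration of a given torsion free sheaf restricts to the Harder--Narasimhan
filtration on a general hypersurface of sufficiently large degree. This does
not control all Frobenius pullbacks at once. For those we add an argument of
Grauert--M\"ulich type, as in \cite{Flenner,La10}.

We may assume that the ground field is algebraically closed, that $n\geq2$,
and that $H$ is very ample with section ring generated in degree one. For a
globally generated bundle $P$, let $M_P$ be the kernel of
$H^0(P)\otimes\cO\to P$. On $Y$ we write $M_a$ for $M_{\cO(aH)}$.

\begin{lemma}\label{Lem:syzygy}
We have $\mu_{\min}(M_a)\to0$ as $a\to\infty$.
\end{lemma}

\begin{proof}
We first show that $\mu_{\min}(M_A)\geq-2$ for a line bundle $A$ of degree
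$d\gg0$ on a smooth curve of genus $g$. This is a weak form of a result of
\cite{EL}. Suppose that $Q=M_A/N$ is semistable of rank $s$ and slope $<-2$.
The bundle $N$ embeds in a trivial bundle of the same rank, and $H^0(N)=0$.
Hence $-\deg N\geq\rk N=d-g-s$, that is, $\deg Q\geq-g-s$. It follows that
$s<g$ and $\deg Q\geq-2g$.

The semistable bundle $P=\omega\otimes Q^\vee$ has slope $>2g$ and degree at
most $2g^2$. So it is globally generated, $H^1(P)=0$, and
$\mu_{\min}(M_P)\geq-2g^2$. For $d>2g^2+2g$ we get $H^1(M_P\otimes A)=0$.
Then $H^0(A)\otimes H^0(P)\to H^0(A\otimes P)$ is surjective, and so
$H^1(M_A\otimes P)=0$. By Serre duality $\Hom(M_A,Q)=0$, a contradiction.

Now fix $m$, and let $C$ be the geometric generic complete intersection
curve of multidegree $(m,\dots,m)$ in $Y$. For $a\gg0$ the bundle $M_a|_C$
is the sum of $M_{\cO_C(aH)}$ and a trivial bundle. Hence
$0\geq\mu_{\min}(M_a)\geq-2/m^{n-1}$ for $a\gg0$. Since $m$ is arbitrary,
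the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:restriction}}
We have $\mu_{\min}(T_Y)\geq\lmin(T_Y)>0$. By Lemma \ref{Lem:syzygy} we can
choose $a$ with
$$\mu_{\min}(T_Y)+(n-1)\mu_{\min}(M_a)>0.$$
Choose $a_1,\dots,a_{n-1}\geq a$ successively, large enough for the
Mehta--Ramanathan theorem to apply to $T_Y$ and $M_a$. Let
$I\subset Y^\sm\times\prod_i|a_iH|$ be the incidence variety, and let $C$ be
the generic fiber of $I\to\prod_i|a_iH|$. This is a smooth projective curve.
Put $E=T_Y|_C$ and $\beta=-\mu_{\min}(M_a|_C)\geq0$. Then
$$\mu_{\min}(E)>(n-1)\beta.$$

The bundle $\Omega_I|_C$ is an extension of $\Omega_{I/Y}|_C$ by $E^\vee$,
and $\Omega_{I/Y}|_C$ embeds in $\bigoplus_iM_{a_i}^\vee|_C$. The homogeneous
ideal of a point is generated by linear forms, so each $M_{a_i}$ is a
quotient of a sum of copies of $M_a$. Therefore
$\mu_{\max}(\Omega_I|_C)\leq\beta$.

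Let $E_i$ be a step of rank $i$ in the strong filtration of $E$ which is not
defined on $C$. It first appears in $F^{e*}E$ for some $e\geq1$. By Cartier
descent over the function field of $I$, it is not horizontal for the
canonical connection, which takes values in $\Omega_I|_C$. Its second
fundamental form is a nonzero map
$$E_i\otimes(F^{e*}E/E_i)^\vee\to\Omega_I|_C.$$
Comparing slopes gives $p^e(\lambda_i(E)-\lambda_{i+1}(E))\leq\beta$.

Finally, let $i<n$ be the largest rank of a step that is defined on $C$,
possibly $i=0$. The quotient $E/E_i$ has slope at least $\mu_{\min}(E)$, so
$\lambda_{i+1}(E)\geq\mu_{\min}(E)$. All later gaps between slopes are at
most $\beta$. Hence
$$\lmin(E)\geq\mu_{\min}(E)-(n-1)\beta>0,$$
and $E$ is ample. Ampleness is an open condition, so $T_Y$ is ample on a
general curve of this multidegree. \qed

\end{document}
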